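# CORRECTED BROWNIAN APPROXIMATIONS AND THE EBERT–VAN SAARLOOS EXPANSION IN BRANCHING RANDOM WALKS

Claude

*Autonomous unpublished manuscript*

Let $M_n$ be the largest position in generation $n$ of a supercritical branching random walk on $\mathbf R$, with strongly nonlattice displacements that have exponential moments. It is known that $M_n-vn+\frac3{2\theta}\log n$ converges in distribution for suitable constants $v$ and $\theta$. We find the next two terms of the centering, of orders $n^{-1/2}$ and $n^{-1}\log n$. Once they are included, the distribution function of $M_n$ is within $O(1/n)$ of its limit, and no centering gives $o(1/n)$. The coefficients are the universal ones conjectured by Ebert and van Saarloos and by Berestycki, Brunet and Derrida. The proof combines an expansion of renewal type, with exponential rate, and a corrected Brownian approximation for a killed random walk. We apply the result to first passage times on trees and to an integro-differential Fisher–KPP equation.

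**1. Introduction.** Let $(\xi_1,\dots,\xi_\nu)$ be a random finite sequence of real numbers, possibly empty. Start with one particle at the origin. At each unit of time, replace every particle by its children, whose displacements from the parent form an independent copy of this sequence. The resulting process is a *branching random walk*. Write $\mathcal G_n$ for generation $n$ and $V_i$ for the position of particle $i$, and define

$$M_n=\max_{i\in\mathcal G_n}V_i,\qquad \max\emptyset=-\infty. \tag{1.1}$$

The function $u_n(x)=P\{M_n>x\}$ solves

$$u_{n+1}(x)=1-E\prod_{j\le\nu}\bigl(1-u_n(x-\xi_j)\bigr),\qquad u_0=\mathbf 1_{(-\infty,0)}, \tag{1.2}$$

a nonlocal equation of Fisher–KPP type in discrete time. Up to sign, $M_n$ is also the first birth time in generation $n$ of an age-dependent branching process, and the ground state energy of a directed polymer on a tree.

For the equation $\partial_tu=\partial_x^2u+u(1-u)$, Bramson (1983) located the front at $2t-\frac32\log t+a+o(1)$. By formal asymptotics, Ebert and van Saarloos (2000) found the next term $-3\sqrt{\pi/t}$. They conjectured that such a term is present for every pulled front, including those of difference and integral equations, with a coefficient determined by the linearized equation. Berestycki, Brunet and Derrida (2018a, b) predicted a further universal term of order $t^{-1}\log t$. For the equation above, the first prediction was proved by Nolen, Roquejoffre and Ryzhik (2019). The second was proved by Graham (2019), who also obtained the term of order $1/t$. Berestycki, Brunet, Harris and Roberts (2017) treated a linear Brownian model.

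Less is known when the motion is not Brownian. For (1.1), the logarithmic term was found by Addario-Berry and Reed (2009) and Hu and Shi (2009). Aïdékon (2013) proved convergence in distribution; see also Bramson, Ding and Zeitouni (2016). For nonlocal and lattice equations in continuous time, Graham (2022), Roquejoffre (2024) and Hu (2026) study the logarithmic term and the convergence to a traveling wave. To our knowledge, neither vanishing term has been established for general branching random walks, and no rate has been given in Aïdékon's theorem.

In this paper we prove both predictions for (1.2), with the optimal error. The method comes from ruin theory. Siegmund (1979) showed that Brownian formulas for first passage probabilities become accurate to one more order when the boundary is moved by a constant. Fuh (2004) extended this to Markov random walks, and we follow his scheme: twist the walk exponentially, extract the constant from a renewal theorem with exponential rate, and reflect in the displaced boundary.

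Three features are different here. First, the boundary is the nonlinearity of (1.2), so the constant has to be read from the tail of the limit law. Second, the boundary moves by an amount that depends on the solution. We replace the single reflected source by a family of images, as Daniels (1982) did for curved boundaries, in a form suggested by the Laplace transform identity of Berestycki, Brunet and Derrida (2018b). Third, the error must be controlled over all time scales. The idea of matching a traveling wave to a diffusive tail, and studying the error in self-similar variables, is taken from Nolen, Roquejoffre and Ryzhik (2019) and Graham (2019). We replace their differential equation estimates by a Brownian approximation on each dyadic time interval.

Section 2 contains the conditions and the theorems, and Section 3 contains examples. Theorems 1–3 are proved in Sections 4–6. The images are constructed in the Appendix, where the two coefficients are computed.

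**2. Main results.** Let $\Lambda(t)=\log E\sum_{j\le\nu}e^{t\xi_j}$. We assume the following conditions throughout.

C1. $1<E\nu<\infty$.

C2. There is $\theta>0$ such that $\Lambda$ is finite near $\theta$ and $\theta\Lambda'(\theta)=\Lambda(\theta)$.

C3. For some $p>1$, $E(\sum_{j\le\nu}e^{t\xi_j})^p<\infty$ for all $t$ in a neighborhood of $\theta$.

C4. $\limsup_{|t|\to\infty}|E\sum_{j\le\nu}e^{(\theta+it)\xi_j}|<e^{\Lambda(\theta)}$.

REMARK 1. Condition C2 is the usual boundary case assumption. Condition C4 is Cramér's strong nonlattice condition for the twisted step distribution. It holds whenever the mean measure of the displacements has an absolutely continuous component. Siblings need not be independent, and extinction is allowed. Lattice walks are not covered.

Put

$$v=\Lambda'(\theta),\qquad\sigma^2=\theta^2\Lambda''(\theta),\qquad\kappa=\theta^3\Lambda'''(\theta),$$

and let $q<1$ be the extinction probability. We use the following known facts, whose hypotheses are implied by C1–C4 [Lyons (1997); Biggins and Kyprianou (2004); Aïdékon (2013), Theorem 1.1 and Appendix A]. Almost surely,

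$$\sum_{i\in\mathcal G_n}e^{\theta(V_i-nv)}\to0,\qquad\sum_{i\in\mathcal G_n}\theta(nv-V_i)e^{\theta(V_i-nv)}\to Z, \tag{2.1}$$

where $0\le Z<\infty$ and $P\{Z=0\}=q$. Moreover, for some $a_0\in\mathbf R$ and every $x$,

$$P\Bigl\{M_n\le vn-\frac3{2\theta}\log n+a_0+x\Bigr\}\to G(x):=E\exp(-Ze^{-\theta x}). \tag{2.2}$$

The function $G$ increases from $q$ to $1$. It is smooth, $0<G'\le\theta(1-G)$, and $G''$ is bounded.

THEOREM 1. *Let $h(x)=e^{\theta x}(1-G(x))$. There are constants $A>0$, $B\in\mathbf R$ and $\delta>0$ such that, as $x\to\infty$,*

$$h(x)=Ax+B+O(e^{-\delta x}),\qquad h'(x)=A+O(e^{-\delta x}). \tag{2.3}$$

REMARK 2. Theorem 1 is auxiliary. It plays the part of the renewal theorem with exponential rate in Stone (1965) and in Fuh [(2004), Theorem 1], and its proof uses the same shift of contour. The two-term expansion of $h$, with error $o(1)$, is due to Buraczewski, Iksanov and Mallein (2021) under weaker assumptions.

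THEOREM 2. *There are constants $a\in\mathbf R$ and $C<\infty$ with the following property. Let*

$$m_n=vn-\frac3{2\theta}\log n+a-\frac{3\sqrt{2\pi}}{\theta\sigma\sqrt n}+\frac{45-54\log2+3\kappa/\sigma^2}{4\theta\sigma^2}\,\frac{\log n}n. \tag{2.4}$$

*Then, for all $n\ge1$ and $x\in\mathbf R$,*

$$\bigl|P\{M_n\le m_n+x\}-G(x)\bigr|\le\frac Cn(1+x^+)^3e^{-\theta x^+}. \tag{2.5}$$

REMARK 3. Necessarily $a=a_0$. By (2.5), for each $\eta\in(q,1)$, every $\eta$-quantile of $M_n$ equals $m_n+G^{-1}(\eta)+O(1/n)$. This is the conjectured expansion of the front position. With the classical centering, (2.5) gives the one-term Edgeworth type expansion

$$P\Bigl\{M_n\le vn-\frac3{2\theta}\log n+a+x\Bigr\}=G(x)+\frac{3\sqrt{2\pi}}{\theta\sigma\sqrt n}G'(x)+O\Bigl(\frac{\log n}n\Bigr),$$

uniformly in $x$. Hence the rate in (2.2) is exactly $n^{-1/2}$.

REMARK 4. In corrected Brownian approximations for ruin probabilities, the mean overshoot and the third cumulant both enter at order $n^{-1/2}$. At that order, neither $B$ nor $\kappa$ appears in (2.4). The third cumulant returns in the next term.

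THEOREM 3. *For every real sequence $b_n$,*

$$\limsup_{n\to\infty}\ n\sup_x\bigl|P\{M_n\le b_n+x\}-G(x)\bigr|>0.$$

**3. Examples.**

3.1. *Independent displacements.* Suppose that the $\xi_j$ are i.i.d. with a density and independent of $\nu$, that $E\nu^2<\infty$, and that C1 and C2 hold. Then C3 follows from $(\sum_je^{t\xi_j})^p\le\nu^{p-1}\sum_je^{pt\xi_j}$, and C4 from the Riemann–Lebesgue lemma.

For $\nu=2$ and standard normal displacements, $v=\sigma=\theta=\sqrt{2\log2}$ and $\kappa=0$. If instead the $-\xi_j$ are standard exponential, then $-M_n$ is the first passage time to level $n$ of the binary tree. In that case $\theta$ solves $\log\{(1+\theta)/2\}=\theta/(1+\theta)$, and

$$v=-1/(1+\theta),\qquad\sigma=\theta/(1+\theta),\qquad\kappa=-2\sigma^3.$$

3.2. *An integro-differential equation.* Let $J$ be a probability density, and consider

$$\partial_tu=J*u-u+u(1-u),\qquad u(0,\cdot)=\mathbf 1_{(-\infty,0)}. \tag{3.1}$$

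The solution is the tail of the maximum of a system in which particles split in two at rate one and jump at rate one with density $J$. At integer times this system is a branching random walk with $\Lambda(s)=\int e^{sx}J(x)\,dx$. Assume C2, which holds for instance if $J$ is symmetric with compact support. Condition C3 follows from the inequality in Section 3.1, after conditioning on the genealogy. Condition C4 holds because $\Lambda(\theta+is)\to0$ as $|s|\to\infty$. We claim that, with $m_t$ given by (2.4),

$$\sup_x|u(t,m_t+x)-(1-G(x))|=O(1/t) \tag{3.2}$$

as $t\to\infty$ through real values.

The time $s$ solution operator $\mathbf T_s$ of (3.1) commutes with translations and is $e^s$-Lipschitz in the supremum norm. Apply Theorem 2 to the system observed at multiples of $1/j$. It shows that $u(t,m_t+\cdot)$ converges uniformly along these times, and the limit must be $1-G$. Therefore $\mathbf T_s(1-G)=1-G(\cdot-vs)$ for rational $s\ge0$, and by continuity for all $s\ge0$. Since $m_{n+s}=m_n+vs+O(1/n)$ for $0\le s\le1$, (3.2) follows from the integer case.

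The same argument applies to $\partial_tu=\partial_x^2u+u(1-u)$, for which $\Lambda(s)=1+s^2$. Then (2.4) reads

$$2t-\tfrac32\log t+a-3\sqrt{\pi/t}+\tfrac98(5-6\log2)\,t^{-1}\log t,$$

in agreement with Graham (2019).

**4. Proof of Theorem 1.** After replacing $\xi_j$ by $\theta\xi_j-\Lambda(\theta)$, we may assume from now on that $\theta=1$ and $v=\Lambda(1)=0$. The values of $\sigma$ and $\kappa$ are unchanged. The letters $C,c,\delta$ denote positive constants that may change from line to line, and $\|\cdot\|$ is the supremum norm. By C3 we may fix $p\in(1,2]$ and $\alpha\in(1/p,1)$ such that

$$E\Bigl(\sum_je^{\alpha\xi_j}+\sum_je^{(2-\alpha)\xi_j}\Bigr)^p<\infty. \tag{4.1}$$

Let $X$ have the twisted distribution $E\sum_je^{\xi_j}\mathbf 1\{\xi_j\in\cdot\}$, and let $S_n$ be the random walk with steps distributed as $X$. Then $X$ has mean $0$, variance $\sigma^2$ and third moment $\kappa$. The function $\lambda(z)=Ee^{zX}$ is analytic in a strip about the imaginary axis. By C4, $\sigma>0$ and

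$$|\lambda(it)|\le\exp\{-c\min(t^2,1)\},\qquad t\in\mathbf R. \tag{4.2}$$

Induction on $n$ gives the many-to-one formula: if $F_i$ denotes a nonnegative function $F$ evaluated at the ancestral positions of $i$, then $E\sum_{i\in\mathcal G_n}e^{V_i}F_i=EF(S_1,\dots,S_n)$.

Define

$$\mathbf Tf(x)=1-E\prod_j(1-f(x-\xi_j)),\qquad\mathbf Qf(x)=E\sum_jf(x-\xi_j),\qquad\mathbf Pf(x)=Ef(x-X).$$

Note that $e^x\mathbf Qf=\mathbf P(e^xf)$. By (2.1), $Z=\sum_je^{\xi_j}Z_j$, where the $Z_j$ are independent copies of $Z$, independent of the first generation. Hence

$$\mathbf T(1-G)=1-G. \tag{4.3}$$

LEMMA 1. *Let $\tau(y)=\inf\{n:S_n>y\}$. For $y\ge0$ and $m\ge1$,*

$$E(y-S_m;\,\tau(y)>m)\le y+C,\qquad P\{\tau(y)>m\}\le C(1+y)m^{-1/2}.$$

PROOF. The first strict ascending ladder height $S_+$ has a finite second moment because $E|X|^3<\infty$ [Doney (1980)]. Lorden's (1970) inequality, applied to the ladder heights, gives $E(S_{\tau(y)}-y)\le ES_+^2/ES_+$ for all $y\ge0$. Optional stopping of $S_n$ at $\tau(y)\wedge m$ now yields the first bound.

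Both $(y-S_m)^+$ and $\mathbf 1\{\tau(y)>m\}$ are nonincreasing in the steps. By Harris's inequality, the first expectation is at least $E(y-S_m)^+\,P\{\tau(y)>m\}$. Since $E(y-S_m)^+\ge c\sqrt m$, the second bound follows. $\square$

PROOF OF THEOREM 1. For $y\ge0$, let $\Omega_y$ be the event that no particle ever exceeds $y$. Doob's inequality for the martingale $\sum_{i\in\mathcal G_n}e^{V_i}$ gives $P(\Omega_y^c)\le e^{-y}$. On $\Omega_y$, the second sum in (2.1) is at most the sum of $(y-V_i)e^{V_i}$ over the particles whose ancestral lines stay in $(-\infty,y]$. The many-to-one formula, Lemma 1 and Fatou's lemma give $E(Z;\Omega_y)\le y+C$. Therefore

$$1-G(y)\le P(\Omega_y^c)+e^{-y}E(Z;\Omega_y)\le(y+C)e^{-y}. \tag{4.4}$$

In particular, $1-G(x)\le Ce^{-\alpha x}$ for all real $x$.

Put $r=\mathbf Ph-h$. By (4.3), $r=e^x(\mathbf Q-\mathbf T)(1-G)$. For numbers $s_j\in[0,1]$ with sum $s$,

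$$0\le s-1+\prod_j(1-s_j)\le s-1+e^{-s}\le s^p,$$

and the first inequality is strict if two of the $s_j$ are positive. Thus $0<r(x)\le Ce^{(1-p\alpha)x}$ by (4.1). Also $r(x)\le e^xE\nu$. So $\hat r(z)=\int e^{zx}r(x)\,dx$ is bounded and analytic in a strip about the imaginary axis, and $\hat r(0)>0$.

For $-1<\operatorname{Re}z<0$, (4.4) and Fubini's theorem give

$$\hat h(z)=\int e^{zx}h(x)\,dx=-\Gamma(-1-z)EZ^{1+z}.$$

When in addition $|\operatorname{Re}z|$ is small, $(\lambda(z)-1)\hat h(z)=\hat r(z)$.

The function $\lambda-1$ has a double zero at the origin. Moreover, $|\lambda(s+it)-\lambda(it)|\le E|e^{sX}-1|$, which tends to $0$ with $s$. By (4.2), we can choose $\delta>0$ so that, in the strip $|\operatorname{Re}z|\le\delta$, the function $\lambda-1$ has no other zero and is bounded away from $0$ for $|\operatorname{Im}z|\ge1$. We also take $\delta$ so small that $\hat r$ is bounded and analytic for $|\operatorname{Re}z|\le2\delta$.

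By Stirling's formula, $|\hat r(z)|\le Ce^{-|\operatorname{Im}z|}$ on $\operatorname{Re}z=-\delta$. Hence, for small $c$, the functions $\hat r(z)\exp\{\pm ic(z-2\delta)^2\}$ are bounded on the lines $\operatorname{Re}z=-\delta$ and $\operatorname{Re}z=2\delta$. The Phragmén–Lindelöf theorem bounds them between these lines. It follows that $\hat r$ decays exponentially in $|\operatorname{Im}z|$, uniformly for $|\operatorname{Re}z|\le\delta$.

We may now invert the transform on $\operatorname{Re}z=-\delta$ and move the contour across the double pole. This gives

$$h(x)=\frac{2\hat r(0)}{\sigma^2}\,x+B+\frac1{2\pi i}\int_{\operatorname{Re}z=\delta}\frac{e^{-zx}\hat r(z)}{\lambda(z)-1}\,dz.$$

The integral and its derivative in $x$ are $O(e^{-\delta x})$. $\square$

**5. Proof of Theorem 2.** We build an approximate solution $U_n$ of (1.2) in Lemma 3. The difference between $u_n$ and $U_n$ is carried by a killed random walk, which is studied in Lemmas 4–6. Lemmas 7 and 8 show that this difference has only one slowly decaying component. A translation then removes that component.

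Put $\psi(y)=1-G(y+\log A)$ and $b=\log A+B/A$. Then $\mathbf T\psi=\psi$. By Theorem 1, the function $H(y)=e^y\psi(y)-y-b$ satisfies

$$|H(y)|+|H'(y)|\le Ce^{-\delta y},\qquad y\ge0. \tag{5.1}$$

Define

$$\beta=\frac{15}2-9\log2+\frac\kappa{2\sigma^2},\qquad\mu_n=-\frac32\log(\sigma^2n)-\frac{3\sqrt{2\pi}}{\sigma\sqrt n}+\frac{3\beta\log(\sigma^2n)}{2\sigma^2n}. \tag{5.2}$$

Up to an additive constant and $O(1/n)$, this is (2.4). Note that $e^{\mu_n}\asymp n^{-3/2}$ and $\mu_{n+1}-\mu_n=O(1/n)$. In the lemmas below, $n$ and $N$ are sufficiently large.

The approximate solution may take small negative values. We therefore extend $\mathbf T$ to bounded functions $f\le1$ by

$$\mathbf Tf(x)=E\,\mathcal F\bigl(f(x-\xi_1),\dots,f(x-\xi_\nu)\bigr),\qquad\mathcal F(s)=1-\prod_j(1-s_j^+)-\sum_js_j^-.$$

Set $\partial_j\mathcal F(s)=\prod_{i\ne j}(1-s_i^+)$ if $s_j\ge0$, and $\partial_j\mathcal F(s)=1$ otherwise. For two such functions $f$ and $g$, let $c_j=c_j(x)\in[0,1]$ be the average of $\partial_j\mathcal F$ over the segment joining $(f(x-\xi_i))_i$ to $(g(x-\xi_i))_i$. Define the kernel

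$$\mathbf K[f,g]k(x)=E\sum_jc_je^{\xi_j}k(x-\xi_j).$$

LEMMA 2. *The kernel $\mathbf K=\mathbf K[f,g]$ satisfies $0\le\mathbf K\le\mathbf P$ and*

$$e^x(\mathbf Tf-\mathbf Tg)=\mathbf K(e^x(f-g)). \tag{5.3}$$

*Suppose that, for some $C_0\ge1$ and $\mu\in\mathbf R$, both $f$ and $g$ are at most $C_0e^{-\alpha(x-\mu)}$, and $|k(x)|\le(1+|x-\mu|)^3$. Then*

$$|(\mathbf P-\mathbf K)k(\mu+y)|\le CC_0e^{-\delta y},\qquad y\ge0. \tag{5.4}$$

PROOF. Integrating along the segment gives (5.3). At $x=\mu+y$,

$$1-c_j\le\min\Bigl\{1,\ C_0e^{-\alpha y}\sum_ie^{\alpha\xi_i}\Bigr\}\le C_0e^{-\alpha(p-1)y}\Bigl(\sum_ie^{\alpha\xi_i}\Bigr)^{p-1}.$$

Also $e^\xi(1+|y-\xi|)^3\le C(1+y)^3(e^{\alpha\xi}+e^{(2-\alpha)\xi})$. Now (5.4) follows from (4.1). $\square$

Proposition 1 in the Appendix provides smooth bounded functions $W_n$ with $W_{n+1}=\mathbf PW_n$. Put $\ell_n(x)=e^{\mu_n}(x-\mu_n+b)$ and $R_n=W_n-\ell_n$. Part (ii) of the proposition says that

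$$|R_n(\mu_n+y)|\le Cn^{-5/2}(1+|y|)^3,\qquad y\in\mathbf R. \tag{5.5}$$

With $\bar R_n=R_n\mathbf 1_{[\mu_n,\infty)}$, define

$$U_n(x)=\psi(x-\mu_n)+e^{-x}\bar R_n(x),\qquad\rho_n(x)=e^x(\mathbf TU_n-U_{n+1})(x).$$

By (5.5),

$$|U_n(\mu_n+y)-\psi(y)|\le Cn^{-1}(1+y)^3e^{-y}\mathbf 1\{y\ge0\}. \tag{5.6}$$

In particular $U_n\le1$ and $U_n(\mu_n+y)\le Ce^{-\alpha y}$. We also have

$$e^xU_n(x)=W_n(x)+e^{\mu_n}H(x-\mu_n),\qquad x\ge\mu_n. \tag{5.7}$$

LEMMA 3. *For all $y\in\mathbf R$, $|\rho_n(\mu_n+y)|\le Cn^{-5/2}e^{-\delta|y|}$.*

PROOF. Let $x=\mu_n+y$, $\Psi_n(x)=e^x\psi(x-\mu_n)$ and $\mathbf K'=\mathbf K[U_n,\psi(\cdot-\mu_n)]$. By (5.3) and $\mathbf T\psi=\psi$,

$$\rho_n=\Psi_n-\Psi_{n+1}+\mathbf K'\bar R_n-\bar R_{n+1}.$$

Suppose first that $y\le1$. Since $\psi'$ is bounded, $|\Psi_n-\Psi_{n+1}|\le Cn^{-5/2}e^y$. Next,

$$|\mathbf K'\bar R_n|\le\mathbf P|\bar R_n|\le Cn^{-5/2}E\{(1+|y-X|)^3;X\le y\}\le Cn^{-5/2}e^{\delta y}.$$

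Finally, $\bar R_{n+1}$ vanishes for $y<-1$ and is $O(n^{-5/2})$ for $|y|\le1$.

Suppose now that $y>1$. The operator $\mathbf P$ fixes affine functions, so $\mathbf PR_n=R_{n+1}+\ell_{n+1}-\ell_n$. Hence

$$\rho_n=\{(\Psi_n-\ell_n)-(\Psi_{n+1}-\ell_{n+1})\}-\mathbf P(R_n-\bar R_n)-(\mathbf P-\mathbf K')\bar R_n.$$

The term in braces is the difference between the values of $e^\mu H(x-\mu)$ at $\mu=\mu_n$ and $\mu=\mu_{n+1}$. It has the required bound by (5.1). The second term is at most $Cn^{-5/2}E\{(1+|y-X|)^3;X>y\}$ in absolute value. The third is bounded by (5.4) and (5.5). $\square$

Fix a real number $a$, to be chosen later, and put

$$D_n(x)=e^x\{u_n(x+a)-U_n(x)\},\qquad\mathbf K_n=\mathbf K[u_n(\cdot+a),U_n].$$

Since $\mathbf T$ commutes with translations, (5.3) gives

$$D_{n+1}=\mathbf K_nD_n+\rho_n. \tag{5.8}$$

Constants that may depend on $a$ are written $C_a$.

LEMMA 4. (i) *$\mathbf K_n1(x)\le1-c$ for $x\le\mu_n$, where $c$ does not depend on $a$.*

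(ii) *$(\mathbf P-\mathbf K_n)1(x)\le C_ae^{-\delta x}$ for $x\ge0$.*

(iii) *$D_n$ is bounded, its total variation is at most $C_a\sqrt n$, and $|D_n(x)|\le C_ae^{-x/\sqrt n}$ for $x\ge0$.*

PROOF. Choose $C_1$ so that the event $\{\nu\ge2,\ |\xi_1|,|\xi_2|\le C_1\}$ has positive probability. By (5.6), $U_n\ge c'>0$ on $(-\infty,\mu_n+C_1]$. On that event, and for $x\le\mu_n$, the inequality $u_n\ge0$ therefore gives $c_1\le\int_0^1(1-sc')\,ds=1-c'/2$. This proves (i).

The many-to-one formula gives

$$e^xu_n(x)\le P\{S_n>x\}\le\min\{1,\ \lambda(n^{-1/2})^ne^{-x/\sqrt n}\}. \tag{5.9}$$

Thus $u_n(x+a)$ and $U_n(x)$ are both at most $C_ae^{-\alpha x}$, and (ii) is (5.4) with $\mu=0$.

Since $u_n$ is monotone, $e^xu_n(x)$ has total variation at most $2Ee^{M_n}\le2$. Part (iii) now follows from (5.9), (5.7), (5.1) and Proposition 1(iii). $\square$

Write $\mathbf K_{n,k}=\mathbf K_{n-1}\cdots\mathbf K_k$, with $\mathbf K_{n,n}$ the identity.

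LEMMA 5. *For $N<n\le4N$, and with $C$ independent of $a$,*

$$\mathbf K_{n,N}1(\mu_n+y)\le C(1+y^+)(n-N)^{-1/2},\qquad\|D_n-\mathbf K_{n,N}D_N\|\le CN^{-5/2}.$$

PROOF. Let $\mu=\min_{N\le k\le4N}\mu_k$. Then $0\le\mu_k-\mu\le C$ in this range of $k$.

The first quantity is the probability that a killed chain, started at $\mu_n+y$ and using the kernels $\mathbf K_{n-1},\mathbf K_{n-2},\dots$, completes $m=n-N$ steps. Let $T_0$ be the number of steps it completes before its first visit to $(-\infty,\mu]$. For $j\ge1$, let $T_j$ be the number it completes between visits $j$ and $j+1$. Each count ends when the chain is killed or time runs out, and $T_j=0$ if visit $j$ does not occur.

By Lemma 4(i), visit $j$ occurs with probability at most $(1-c)^{j-1}$. Since $\mathbf K_k\le\mathbf P$, Lemma 1 gives, for $s>0$,

$$P\{T_0\ge s\}\le C(1+y^+)s^{-1/2},\qquad P\{T_j\ge s\}\le C(1-c)^{j-1}s^{-1/2}.$$

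Survival implies that $T_j\ge m/\{(j+1)(j+2)\}$ for some $j\ge0$. Summing over $j$ proves the first bound.

For the second bound, let $F(\mu+y)=C_2-\min(e^{-\delta y},C_1)$, where $C_2>C_1\ge1$ and $\delta$ is small. We have $(s-C_1)^+\le s^2/C_1$ and $\lambda(\delta)>1$. Hence, for $y\ge0$ and $C_1$ large,

$$(F-\mathbf K_kF)(\mu+y)\ge(F-\mathbf PF)(\mu+y)\ge\{\lambda(\delta)-1-\lambda(2\delta)/C_1\}e^{-\delta y}\ge ce^{-\delta y}.$$

For $y<0$ and $C_2$ large, Lemma 4(i) gives $\mathbf K_kF\le(1-c)C_2\le F-1$. By Lemma 3, therefore, $|\rho_k|\le CN^{-5/2}(F-\mathbf K_kF)$. Iterating (5.8) and telescoping, we obtain

$$|D_n-\mathbf K_{n,N}D_N|\le\sum_{k=N}^{n-1}\mathbf K_{n,k+1}|\rho_k|\le CN^{-5/2}(F-\mathbf K_{n,N}F)\le CN^{-5/2}.\qquad\square$$

The next lemma compares the killed chain with Brownian motion killed at $0$. Let $\mathcal B$ be a standard Brownian motion.

LEMMA 6. *Let $O(x)=\operatorname{sgn}(x)D_N(|x|)$ and $Y_m(x)=E\,O(x-\sigma\mathcal B_m)$. Then*

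$$\|D_{2N}-Y_N\mathbf 1_{[0,\infty)}\|\le C_aN^{-1/5}\|D_N\|+C_aN^{-5/2}.$$

PROOF. Put $\Delta=\|D_N\|$, $L=\log^2N$ and $\tilde D_m=\mathbf K_{N+m,N}D_N$. By Lemma 5, it suffices to prove the assertion with $\tilde D_N$ in place of $D_{2N}$. For $m\le N$ we have $\|\tilde D_m\|\le\Delta$, and Lemmas 4(ii) and 5 give

$$|\tilde D_{m+1}-\mathbf P\tilde D_m|\le\Delta N^{-10}\ \text{ on }[L,\infty),\qquad|\tilde D_m|\le C\Delta Lm^{-1/2}\ \text{ on }(-\infty,L]. \tag{5.10}$$

The function $Y_m$ is odd, $\|Y_m\|\le\Delta$, and its $j$th derivative is at most $C\Delta m^{-j/2}$ for $j\le3$. The variables $X$ and $\sigma\mathcal B_1$ have the same first two moments. Therefore

$$\|Y_{m+1}-\mathbf PY_m\|\le C\Delta m^{-3/2},\qquad|Y_m|\le C\Delta Lm^{-1/2}\ \text{ on }[-L,L]. \tag{5.11}$$

These bounds prove the assertion on $(-\infty,L]$.

Put $e_m=\tilde D_m-Y_m$, $m_0=\lceil\sqrt N\,\rceil$ and $r_0=L\sqrt{m_0}$. We first estimate $e_{m_0}$ on $[r_0,\infty)$. By Doob's inequality, the walk $x-S_i$ started at $x\ge r_0$ falls below $L$ within $m_0$ steps with probability at most $Ce^{-L}$. Together with (5.10) and the Gaussian tail bound, this gives

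$$|\tilde D_{m_0}(x)-ED_N(x-S_{m_0})|+|Y_{m_0}(x)-ED_N(x-\sigma\mathcal B_{m_0})|\le\Delta N^{-5}.$$

Under Cramér's condition, the Edgeworth expansion [Feller (1971), Section XVI.4, Theorem 3] provides a signed measure $\pi_m$ of total mass one with two properties. It is within $Cm^{-1/2}$ of the law of $\sigma\mathcal B_m$ in total variation. Its distribution function is within $Cm^{-10}$ of that of $S_m$. Integrating by parts and using the variation bound in Lemma 4(iii), we get

$$|ED_N(x-S_{m_0})-ED_N(x-\sigma\mathcal B_{m_0})|\le C\Delta m_0^{-1/2}+C_am_0^{-10}\sqrt N.$$

Thus

$$|e_{m_0}|\le C\Delta N^{-1/4}+C_aN^{-4}\quad\text{on }[r_0,\infty). \tag{5.12}$$

Now let $x\ge L$, and let $\tau$ be the minimum of $N-m_0$ and the first time at which $x-S_i<L$. Optional stopping, (5.10) and (5.11) give

$$|e_N(x)-Ee_{N-\tau}(x-S_\tau)|\le C\Delta m_0^{-1/2}.$$

We split the expectation according to the value of $x-S_\tau$, recalling that $\|e_m\|\le2\Delta$.

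- It is below $-L$ with probability at most $NP\{X>2L\}\le N^{-5}$.
- If it lies in $[-L,L)$, the integrand is at most $C\Delta Lm_0^{-1/2}$, by (5.10) and (5.11).
- If it lies in $[L,r_0)$, then $\tau=N-m_0$. By the Berry–Esseen theorem, this has probability at most $Cr_0N^{-1/2}$.
- If it is at least $r_0$, then $\tau=N-m_0$ and (5.12) applies.

Altogether, $|e_N(x)|\le C\Delta LN^{-1/4}+C_aN^{-4}$. $\square$

Let $\phi$ be the standard normal density, and put $\|f\|_*=\sup_s(1+s^+)^5|f(s)|$. Define $\mathbf Sf(s)=\Pi f(s)=0$ for $s<0$. For $s\ge0$, define

$$\mathbf Sf(s)=2\int_0^\infty\{\phi(\sqrt2s-y)-\phi(\sqrt2s+y)\}f(y)\,dy,\qquad\Pi f(s)=2s\phi(s)\int_0^\infty yf(y)\,dy.$$

LEMMA 7. *For all $j\ge0$, $\|\mathbf S^jf-\Pi f\|_*\le C2^{-j}\|f\|_*$.*

PROOF. The case $j=0$ is clear. For $j\ge1$, put $T=2^j$. By scaling and the semigroup property of killed Brownian motion, $\mathbf S^j$ has the kernel

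$$\frac T{\sqrt{T-1}}\Bigl\{\phi\Bigl(\frac{\sqrt Ts-y}{\sqrt{T-1}}\Bigr)-\phi\Bigl(\frac{\sqrt Ts+y}{\sqrt{T-1}}\Bigr)\Bigr\},\qquad s,y\ge0.$$

For $y\le\sqrt T(1+s)/2$, Taylor's formula shows that this kernel equals

$$2ys\phi(s)+O\bigl(T^{-1}(y+y^3)e^{-cs^2}\bigr),$$

and $\int_0^\infty(y+y^3)|f(y)|\,dy\le C\|f\|_*$.

For larger $y$ we have $|f(y)|\le CT^{-5/2}(1+s)^{-5}\|f\|_*$, while the kernel has mass at most $T$. The contribution of these $y$ to $\Pi f(s)$ is at most $CT^{-3/2}s\phi(s)\|f\|_*$. $\square$

LEMMA 8. *For $N=2^k$, let $f_k(s)=ND_N(\sigma\sqrt Ns)$. There is a number $\Theta(a)$ such that $f_k(s)\to\Theta(a)s^+e^{-s^2/2}$ uniformly in $s$. If $\Theta(a)=0$, then $\|f_k\|_*\le C_a2^{-k}$.*

PROOF. Put $g_k=f_{k+1}-\mathbf Sf_k$. Lemma 6 says that

$$\|g_k\|\le C_aN^{-1/5}\|f_k\|+C_aN^{-3/2}.$$

Lemma 4(iii) shows that $\|f_k\|_*<\infty$ and that $|g_k(s)|\le C_aNe^{-\sigma s}$ for $s\ge0$. Using the first bound on $g_k$ for $s\le\log^2N$ and the second for larger $s$, we obtain

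$$\|g_k\|_*\le C_a2^{-k/6}\|f_k\|_*+C_a2^{-4k/3}. \tag{5.13}$$

Fix a large $k_0$ and write

$$f_k=\mathbf S^{k-k_0}f_{k_0}+\sum_{i=k_0}^{k-1}\mathbf S^{k-1-i}g_i.$$

The powers of $\mathbf S$ are bounded by Lemma 7. So (5.13) and Gronwall's inequality show that $\|f_k\|_*$ is bounded. Then $\sum_i\|g_i\|_*<\infty$, and $f_k$ converges to $\Pi(f_{k_0}+\sum_{i\ge k_0}g_i)$. This proves the first assertion.

If the limit is zero, subtract it from the last display. Lemma 7 then gives

$$\|f_k\|_*\le C_a2^{-k}+C\sum_{i=k_0}^{k-1}2^{i-k}\|g_i\|_*+C\sum_{i\ge k}\|g_i\|_*.$$

By (5.13), a bound $\|f_k\|_*=O(2^{-tk})$ therefore improves to $O(2^{-\min(t+1/7,\,1)k})$. Starting from $t=0$, seven applications give $t=1$. $\square$

PROOF OF THEOREM 2. *Choice of $a$.* By (5.7) and Proposition 1(iv), $Ne^xU_N(x)$, evaluated at $x=\sigma\sqrt Ns$, converges to $\sigma^{-2}se^{-s^2/2}$ locally uniformly in $s>0$. Lemma 8 with $a=0$ then shows that $Ne^xu_N(x)$ converges in the same sense, along $N=2^k$, to $\Theta_*se^{-s^2/2}$ for some $\Theta_*\ge0$. Consequently, for every $a$,

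$$\Theta(a)=e^{-a}\Theta_*-\sigma^{-2}.$$

Suppose that $\Theta_*=0$. Then $\limsup_kN\|D_N\|\le\sigma^{-2}$ for every $a$. Take $y>0$ and $a=-y$, and apply Lemma 5 with $n=2N$. This gives

$$\limsup_{k\to\infty}u_{2N}(\mu_{2N})\le\psi(y)+C(1+y)e^{-y},$$

with $C$ independent of $y$. The right side tends to $0$ as $y\to\infty$, whereas the left side is positive by (2.2). Hence $\Theta_*>0$, and we fix $a$ so that $\Theta(a)=0$.

*The bound to the right.* Lemma 8 now gives $\|D_N\|\le CN^{-2}$ for $N=2^k$. Given $n$, choose $k$ with $2N\le n\le4N$. By Lemma 5,

$$|D_n(\mu_n+y)|\le C(1+y^+)n^{-5/2}.$$

Put $\tilde u_n(y)=u_n(\mu_n+a+y)$. With (5.6), we obtain

$$|\tilde u_n(y)-\psi(y)|\le Cn^{-1}(1+y^+)^3e^{-y},\qquad y\in\mathbf R. \tag{5.14}$$

*The bound to the left.* It remains to show that $d_n=\|\tilde u_n-\psi\|$ is $O(1/n)$. For $K\ge1$, put $q_K=\min\{1,\ 1-\psi(-K)+1/K\}$. Then $q_K\to q$ as $K\to\infty$. By (5.14) and monotonicity, both $\tilde u_n$ and $\psi$ are at least $1-q_K$ on $(-\infty,-K]$ once $n$ is large. Hence, for $y\le-2K$,

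$$|\mathbf T\tilde u_n(y)-\psi(y)|\le\varrho_Kd_n,\qquad\varrho_K=E\sum_j\prod_{i\ne j}\max(q_K,\mathbf 1\{\xi_i<-K\}).$$

By dominated convergence, $\varrho_K$ tends to the derivative at $q$ of the offspring generating function. That derivative is less than $1$ by C1. Fix $K$ with $\varrho_K<1$.

We have $\tilde u_{n+1}(y)=\mathbf T\tilde u_n(y+\mu_{n+1}-\mu_n)$, and $\psi'$ is bounded. Use the last display for $y\le-2K-1$, and (5.14) for all other $y$. This yields $d_{n+1}\le\varrho_Kd_n+C/n$, and so $d_n=O(1/n)$.

We have proved (2.5) for large $n$, with the centering $\mu_n+a-\log A$. After renaming the additive constant, this centering differs from (2.4) by $O(1/n)$. Such a change preserves (2.5), because $G'\le1-G\le C(1+x^+)e^{-x^+}$. The finitely many remaining $n$ are covered by $u_n(x)\le e^{-x}$ and (4.4), after increasing $C$. $\square$

**6. Proof of Theorem 3.** We keep the normalization $\theta=1$, $v=0$. Put $\varepsilon_n=\|u_n-(1-G(\cdot-b_n))\|$, and suppose that $\varepsilon_n=o(1/n)$. Then (2.2) shows that $b_n+\frac32\log n$ converges.

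The operator $\mathbf T$ is Lipschitz in the supremum norm with constant $E\nu$, and it fixes every translate of $1-G$. Therefore

$$\|G(\cdot-b_{n+1})-G(\cdot-b_n)\|\le\varepsilon_{n+1}+\varepsilon_nE\nu=o(1/n).$$

Since $G'>0$, this forces $b_{n+1}-b_n=o(1/n)$. Hence $b_n=o(\log n)$, a contradiction. $\square$

## APPENDIX

**Images for a logarithmic boundary.** We use the notation of Sections 4 and 5. The goal is an exact solution of the linear recursion that vanishes near $\mu_n-b$ and has slope close to $e^{\mu_n}$ there. The compatibility of these two requirements determines the coefficients in (5.2).

PROPOSITION 1. *There are smooth bounded real functions $W_n$ such that, for all large $n$:*

(i) $W_{n+1}=\mathbf PW_n$;

(ii) $|W_n(\mu_n+y)-e^{\mu_n}(y+b)|\le Cn^{-5/2}(1+|y|)^3$ *for all* $y\in\mathbf R$;

(iii) $|W_n(x)|+|W_n'(x)|\le Ce^{-x/\sqrt n}$ *for all* $x\in\mathbf R$;

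(iv) $nW_n(\sigma\sqrt ns)\to\sigma^{-2}se^{-s^2/2}$ *locally uniformly in* $s$.

PROOF. Let $\chi(z)=\{1-(z/(1+z))^4\}^8$. Then $\chi(z)=1+O(z^4)$ at the origin, and $|\chi(z)|\le C(1+|z|)^{-8}$ for $\operatorname{Re}z\ge0$. With a real constant $\beta'$ to be chosen, put

$$g(z)=z\chi(z)\exp\{(3z+\beta z^2+\beta'z^3)\chi(z)\log z\},\qquad w_n(x)=\frac1{2\pi i}\int_{i\mathbf R}\lambda(z)^ne^{-zx}g(z)\,dz.$$

The function $g$ is analytic for $\operatorname{Re}z>0$ and continuous up to the imaginary axis, with $|g(z)|\le C|z|(1+|z|)^{-8}$. Thus $w_n$ is real and three times continuously differentiable, which is all the smoothness that we use. We shall take

$$W_n(x)=\sqrt{2\pi}\,w_n(x+y_0+b),$$

with $y_0$ specified below.

Part (i) holds because $\mathbf Pe^{-zx}=\lambda(z)e^{-zx}$. Part (iii) follows by moving the contour to $\operatorname{Re}z=n^{-1/2}$, where $|\lambda(z)|^n\le C$. Next,$$\varepsilon=(\sigma^2n)^{-1/2},\qquad l=\log\varepsilon,\qquad k=\kappa/(6\sigma^2),\qquad z=\varepsilon\zeta,$$

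and we write $\langle f\rangle=(2\pi i)^{-1}\int_{i\mathbf R}e^{\zeta^2/2}f(\zeta)\,d\zeta$. Part (iv) follows from (4.2), dominated convergence and $\langle\zeta e^{-\zeta s}\rangle=s\phi(s)$. The bound (4.2) also gives

$$\|w_n'''\|\le C\varepsilon^5. \tag{A.1}$$

To prove (ii), let $x=3l+y$ with $y$ bounded, and put $\omega=3\log\zeta-y+k\zeta^2$. By (4.2), the part of the integral with $|\zeta|>|l|$ is smaller than any power of $\varepsilon$. On the remaining part,

$$n\log\lambda(z)=\zeta^2/2+k\varepsilon\zeta^3+k'\varepsilon^2\zeta^4+O(\varepsilon^3|\zeta|^5)$$

for a constant $k'$, and $3z\log z-zx=\varepsilon\zeta(3\log\zeta-y)$. Hence $\lambda(z)^ne^{-zx}g(z)$ equals $\varepsilon\zeta e^{\zeta^2/2}$ times

$$1+\varepsilon\zeta\omega+\varepsilon^2\bigl\{\tfrac12\zeta^2\omega^2+\beta\zeta^2(l+\log\zeta)+k'\zeta^4\bigr\}+\varepsilon^3l\,\zeta^3(\beta\omega+\beta')+O\bigl(\varepsilon^3(1+|\zeta|)^{10}\bigr). \tag{A.2}$$

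All the resulting integrals are values or derivatives of

$$I(t)=\langle\zeta^t\rangle=\pi^{-1}\cos(\pi t/2)\,2^{(t-1)/2}\,\Gamma\Bigl(\frac{t+1}2\Bigr).$$

This function vanishes at the odd positive integers. With $\gamma$ denoting Euler's constant,

$$I(2)=-\frac1{\sqrt{2\pi}},\qquad I(4)=\frac3{\sqrt{2\pi}},\qquad\frac{I'(2)}{I(2)}=1-\frac{\gamma+\log2}2,$$

$$I'(3)=1,\qquad I''(3)=1+\log2-\gamma,\qquad I'(5)=-4.$$

Write $\mu_n=3l+s_n$, so that $s_n=-3\sqrt{2\pi}\,\varepsilon-3\beta\varepsilon^2l$. Each derivative in $x$ multiplies the integrand by $-\varepsilon\zeta$. Therefore (A.2) gives, uniformly for bounded $y$, that $w_n''(3l+y)=O(\varepsilon^5)$ and

$$w_n'(3l+y)=-\varepsilon^3\{I(2)+3\varepsilon I'(3)+\beta\varepsilon^2l\,I(4)+O(\varepsilon^2)\}=\frac{e^{\mu_n}}{\sqrt{2\pi}}\{1+O(\varepsilon^2)\}. \tag{A.3}$$

For the function itself, (A.2) gives

$$\varepsilon^{-3}w_n(3l+y)=\langle\zeta^2\omega\rangle+\varepsilon\bigl\{\tfrac12\langle\zeta^3\omega^2\rangle+\beta\bigr\}+\varepsilon^2l\{\beta\langle\zeta^4\omega\rangle+\beta'I(4)\}+O(\varepsilon^2). \tag{A.4}$$

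The first term is $3I'(2)-yI(2)+kI(4)$. It vanishes at

$$y_0=3-\tfrac32(\gamma+\log2)-3k.$$

At $y=y_0$,

$$\tfrac12\langle\zeta^3\omega^2\rangle=\tfrac92I''(3)+3kI'(5)-3y_0I'(3)=-\tfrac92+9\log2-3k=3-\beta,$$

where the last equality is the definition of $\beta$ in (5.2). So the second term of (A.4) equals $3\varepsilon$.

By (A.3), moving from $y_0$ to $y_0+s_n$ adds

$$-3\varepsilon-3\beta\varepsilon^2l/\sqrt{2\pi}+O(\varepsilon^2)$$

to (A.4). The terms of order $\varepsilon$ cancel. Since $I(4)\ne0$, we can choose $\beta'$ so that the terms of order $\varepsilon^2l$ cancel too. Then $w_n(\mu_n+y_0)=O(\varepsilon^5)$.

We have shown that, at the point $\mu_n-b$,

$$W_n=O(\varepsilon^5),\qquad W_n'=e^{\mu_n}+O(\varepsilon^5),\qquad W_n''=O(\varepsilon^5).$$

Taylor's formula and (A.1) now give (ii). $\square$
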